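# Weighted $k$-Server Remains Singly Exponential Beyond Uniform Metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the weighted $k$-server problem, a move costs the server's weight times the distance travelled. Bijoy, Mondal, and Chiplunkar showed that randomization makes the competitive ratio singly exponential in $k$ on uniform metrics, and asked what happens on other metrics. There, the best ratio in terms of $k$ alone is a tower function. We show that the singly exponential bound nevertheless extends to every metric, at a price that is only polylogarithmic in the aspect ratio $\Delta$. For arbitrary weights and any number of points, we give a randomized $2^k\cdot\mathrm{poly}(k,\log\Delta)$-competitive algorithm. On trees of depth $d$ with arbitrary edge lengths, we obtain the ratio $(d+1)^k\cdot\mathrm{poly}(k,d)$, with no dependence on $\Delta$. Both results hold for generalized $k$-server. The bases $2$ and $d+1$ are optimal, and a polynomial dependence on $\log\Delta$ is necessary until $\Delta$ is itself a tower of height about $k$.

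## 1 Introduction

In the $k$-server problem of Manasse, McGeoch, and Sleator [MMS88], $k$ identical servers occupy points of a metric space. Requests to points arrive one by one, and a server must reach each of them before the next is revealed. The cost is the total distance travelled. An online algorithm is *$c$-competitive* if its expected cost on every request sequence is at most $c$ times the optimal offline cost, plus a constant independent of the sequence. Throughout, the adversary is oblivious.

For identical servers, the deterministic ratio does not depend on the shape of the metric. Koutsoupias and Papadimitriou [KP95] proved a ratio of $2k-1$ on every metric. Coester, Koutsoupias, and Zbysiński [CKZ26] recently obtained the optimal ratio $k$.

### Weighted $k$-server

Suppose now that server $i$ has weight $w_i$ and pays $w_i$ per unit of distance. The goal is a ratio that does not depend on the weights. On uniform metrics, the deterministic ratio is doubly exponential in $k$, by results of Fiat and Ricklin [FR94] and Bansal, Eliáš, and Koumoutsos [BEK17]. Ayyadevara and Chiplunkar [AC21] proved that the randomized ratio on uniform metrics is $\Omega(2^k)$. Bijoy, Mondal, and Chiplunkar [BMC25] gave a randomized $\exp(O(k^2))$-competitive algorithm, and Hwang [Hwa26] lowered this to $2^{O(k)}$. The authors of [BMC25] proposed studying classes of metrics, such as trees, with unbounded *aspect ratio* $\Delta$. This is the largest distance divided by the smallest nonzero distance.

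On arbitrary metrics, competitive algorithms were found for $k=2$ by Sitters and Stougie [SS06], and for $k=3$ by Faghfoor Maghrebi and Zhang [FZ26]. Bienkowski [Bie26] and Celli et al. [CCC+26] then handled every $k$. The ratio in [CCC+26] is a tower of height about $k$. That paper also proves tower lower bounds, for deterministic algorithms in the weighted problem and for randomized algorithms in the generalized problem defined below. It mentions preliminary doubly exponential upper bounds for hierarchically separated trees of constant height, and for weighted stars with constantly many distinct weights.

Two further bounds are immediate. Treating the metric as uniform gives $\Delta\cdot2^{O(k)}$. Treating an $n$-point instance as a task system with $n^k$ states gives $O(k^2\log^2n)$ [BCLL19]. So on general metrics with unboundedly many points, the known ratios are either linear in $\Delta$ or a tower in $k$. Our main result improves the first of these exponentially in $\Delta$.

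**Theorem 1.** *On every finite metric of aspect ratio at most $\Delta$, and for all weights, weighted $k$-server has a randomized $O(2^k k^{11}\log^5(2\Delta))$-competitive algorithm.*

Thus the worst-case ratio is $2^{k+o(k)}$ whenever $\log\Delta=2^{o(k)}$, and it remains $2^{O(k)}$ even for doubly exponential $\Delta$. On trees of bounded depth, the aspect ratio plays no role.

**Theorem 2.** *On every finite tree of depth at most $d$ with arbitrary edge lengths, and for all weights, weighted $k$-server has a randomized $O((d+1)^k k^2d^2\log(2kd))$-competitive algorithm.*

For weighted stars this is $O(2^kk^2\log 2k)$, within a polynomial factor of the lower bound for uniform metrics. The lower bounds of [CCC+26] show that some dependence on $\Delta$ and $d$ is needed. The next theorem measures that dependence.

**Theorem 3.** *There is an absolute constant $C$ for which the following lower bounds hold for randomized weighted $k$-server with suitable weights.*

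*(a) For every $d$, some tree of depth $d$ forces the ratio $\Omega((d+1)^{k-\log^*d-C})$.*

*(b) If $\log^*\Delta\le k-C$, some metric of aspect ratio at most $\Delta$ forces the ratio $\Omega(2^k+(\log\Delta)^{1/3})$.*

In the range of (b), the worst-case ratio is therefore $(2^k\log 2\Delta)^{\Theta(1)}$. On trees of fixed depth $d$, it is $(d+1)^k$ up to a factor polynomial in $k$.

### Generalized $k$-server

In the generalized problem of Koutsoupias and Taylor [KT04], server $i$ moves in its own metric space $M_i$. A request $r$ names a point $r[i]$ in every $M_i$, and it is served once some server $i$ stands on $r[i]$. Weighted $k$-server is the case in which the $M_i$ are scaled copies of one space and all entries of a request coincide. We prove our upper bounds directly in this setting.

**Theorem 4.** *The bound of Theorem 1 holds for generalized $k$-server when every $M_i$ has aspect ratio at most $\Delta$. The bound of Theorem 2 holds when every $M_i$ is a tree metric of depth at most $d$. The scales of different spaces may be unrelated.*

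### Our techniques

On trees, we run multiplicative weights on a tree of partial configurations. The dynamics resemble the mirror descent algorithms of [BCLL19, CL19], whose guarantees depend on the number of points. To remove that dependence, we feed probability into requested locations at a rate proportional to the algorithm's own cost. This is a continuous version of the demand vectors of [BMC25]. The potential compares the algorithm with the offline solution and with the solutions obtained from it by removing servers. Counting these comparisons produces the factor $(d+1)^k$.

Treating a general metric as a hierarchy of depth $\log\Delta$ would lead to a ratio like $(\log\Delta)^k$, so Theorem 1 needs another idea. We select, online, a subsequence of at most $\exp(2^k\mathrm{poly}(k,\log\Delta))\cdot\mathrm{OPT}$ requests. Every configuration with a cheap recent history at all scales serves the other requests for free. An algorithm that stays among such configurations only has to guess which selected requests the optimum uses. Guessing costs the logarithm of the number of choices.

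The bound on the number of selected requests uses the tree algorithm only for $d=1$. That case gives a measure on the requests under which no set of small measure can account for almost all of the optimum. Related statements, with much larger constants for general $k$, are the path-combining lemmas of [FZ26, Bie26] and the Witness Lemma of [CCC+26]. We combine this measure with a triangular counting argument in the spirit of [Fra82, BEKN23].

We take the use of phases and parallel simulation from [BMC25], and the restriction of requests to balls from [FZ26, Bie26]. Our lower bound adapts the recursion of [BEK17, AC21] to trees.

### Organization of the paper

Section 2 sets up a version of the problem with penalties. Section 3 treats trees. Section 4 selects the requests and counts them. Section 5 constructs recursive strategies, and Section 6 derives the main theorem. Appendix A contains two routine proofs, and Appendix B proves Theorem 3.

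## 2 Preliminaries

The spaces $M_1,\dots,M_k$ are finite and have at least two points each. We use a *blank* symbol $\bot$, at infinite distance from everything. A *tuple* is an element of $\prod_i(M_i\cup\{\bot\})$. From now on, both requests and configurations are tuples.

**Definition 5.** A tuple $x$ *serves* a request $r$ if $x[i]=r[i]\ne\bot$ for some $i$. A *route* for a sequence $\sigma$ assigns a tuple to each request. Its *cost* is the number of requests not served by their tuples, plus, for each $i$, the length of the walk through the non-blank $i$'th entries of the route. The minimum cost of a route is $\mathrm{OPT}(\sigma)$.

For a tuple $x$ and $s\ge0$, the *masked* sequence $\sigma|_{x,s}$ is obtained by blanking every entry $r[i]$ at distance more than $s$ from $x[i]$.

Note that a route chooses the first position of each server for free. The triangle inequality gives the following.

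**Observation 6.** *Deleting requests does not increase $\mathrm{OPT}$. Appending a request increases it by at most $1$. The optima of disjoint intervals of $\sigma$ sum to at most $\mathrm{OPT}(\sigma)$. Blanking the entries of a route that do not match the current request does not increase its cost.*

**Lemma 7.** *Suppose an online algorithm outputs, for every $\sigma$, a route of expected cost at most $c\cdot\mathrm{OPT}(\sigma)+c'$. Then generalized $k$-server on the same spaces has a $c$-competitive algorithm.*

We also need the standard way of combining online algorithms, due to Blum and Burch [BB00]. An *expert* is a randomized online algorithm that outputs a route. It may *quit* at a time determined by the requests, after which its cost is infinite.

**Lemma 8.** *Consider finitely many experts such that joining pieces of their routes costs at most $D$ per junction, and let $\varepsilon>0$. There is an online algorithm that always follows one of the experts and has the following property. If a fraction $q>0$ of the experts have expected cost at most $C$ on a prefix, then its expected cost on that prefix is at most $(1+\varepsilon)(C+(D/\varepsilon)\ln(1/q))$.*

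Both lemmas are proved in Appendix A.

## 3 Trees of Bounded Depth

In this section, each $M_i$ is a set of vertices of a rooted tree with positive edge lengths and depth at most $d$. By Observation 6, we may let a route use all vertices of the tree.

### Labels and nodes

Below each point of depth less than $d$, hang a private path that reaches depth $d$. Make its edges no longer than any original edge. For $p\in M_i$, let $z_1,\dots,z_d$ be the non-root vertices of the resulting root path of $p$. Let $\ell_j$ be the largest length of an edge entering one of $z_j,\dots,z_d$.

The $j$'th *label* of $p$ is $(i,z_j,\ell_1,\dots,\ell_j)$. Its *length* is $\ell_j$. Its *place* is $z_j$, or $p$ if $z_j$ is an added vertex. The labels of a point have non-increasing lengths, each determines the earlier ones, and the last determines the point. The distance from the place of a label to the previous place (the root, for $j=1$) is at most the label's length.

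**Observation 9.** *If $p,p'\in M_i$, every label of $p$ that is not a label of $p'$ has length at most $\mathrm{dist}(p,p')$.*

*Proof.* Let $j$ be the first index at which the labels differ. Either the two points have different $z_j$, or they have different $\ell_j$. In both cases, the larger of the two values $\ell_j$ is the length of an edge that the two root paths do not share. Such an edge is an added edge or lies between $p$ and $p'$, so its length is at most $\mathrm{dist}(p,p')$. Later labels are no longer. ∎

A *node* is a list of labels with non-increasing lengths in which the labels of each server form an initial segment of the labels of some point. The nodes form a tree $\mathcal T$. Its root $o$ is the empty list, and a child is obtained by appending a label. We also give every node one additional child, which is a *leaf*.

For a child $v$, let $\ell_v$ be the length of the appended label, or the smallest length of any label if $v$ is a leaf. This is the length of the edge above $v$. These lengths do not increase down $\mathcal T$, and its depth is at most $H=kd+1$. Let $\ell_{\max}$ be the largest length.

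A node and its leaf represent the configuration in which each server stands at the place of its last label, or at its root if it has none. Distances in $\mathcal T$ dominate distances between these configurations. A node *covers* $r$ if it contains the last label of some $r[i]$. Its configuration then serves $r$. A child is *requested* if its appended label is a label of some $r[i]$. A node has at most $k$ requested children.

### The algorithm

Put $\varepsilon=1/(6H)$ and $\delta=\varepsilon/k$. Each node $u$ keeps a probability distribution $(\pi_v)$ on its children, initially uniform. Let $m_v$ be the product of these probabilities along the path from $o$ to $v$.

Each request is processed for one unit of continuous time. A leaf $v$ has $c_v=0$ if its parent covers the request, and $c_v=1$ otherwise. For a node $u$, with $v$ ranging over its children, define bottom-up
$$\bar c_u=\sum_v\pi_vc_v,\qquad c_u=\varepsilon\lambda_u+(1-3\varepsilon)\bar c_u,\qquad g_u(\ell)=\lambda_u+\sum_{v:\,\ell_v\le\ell}\pi_vc_v,$$
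$$\ell_v\dot\pi_v=\pi_v(\lambda_u-c_v)+\delta\cdot\mathbb I[v\text{ is requested}]\cdot g_u(\ell_v).\tag{1}$$
The number $\lambda_u$ is determined by $\sum_v\dot\pi_v=0$, that is,
$$\lambda_u\Big(\sum_v\frac{\pi_v}{\ell_v}+\sum_{v\text{ req.}}\frac{\delta}{\ell_v}\Big)=\sum_v\frac{\pi_vc_v}{\ell_v}-\sum_{v\text{ req.}}\frac\delta{\ell_v}\sum_{v':\,\ell_{v'}\le\ell_v}\pi_{v'}c_{v'}.$$

The subtracted term is at most $\varepsilon$ times the first term on the right. By induction, $\lambda_u,c_u\in[0,1]$, and both vanish if $u$ covers the request. The vector field is smooth and satisfies $\dot\pi_v\ge-\pi_vc_v/\ell_v$. Hence the solution exists for all time and stays positive.

Let $P_u=(1-2\varepsilon)\sum_v\ell_v\pi_v$. Summing (1) over the children gives $\sum_v\ell_v\dot\pi_v\le(1+\varepsilon)\lambda_u-(1-\varepsilon)\bar c_u$. Together with the definition of $c_u$, this yields
$$\lambda_u-\dot P_u\ge c_u\qquad\text{and}\qquad g_u(\ell)\le c_u/\varepsilon.\tag{2}$$

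For each request, the algorithm picks the instant of its time unit at which $\sum_{\text{leaves }v}m_vc_v$ is smallest. It moves to the distribution on leaves at that instant, using an optimal coupling. Let $\gamma_t$ be the integral of $c_o$ over the $t$'th request, and let $\Gamma=\sum_t\gamma_t$.

**Lemma 10.** *The expected cost of the algorithm is at most $6H^2\Gamma+H\ell_{\max}$.*

*Proof.* We have $\bar c_u\le c_u/(1-3\varepsilon)$ and $(1-3\varepsilon)^H\ge1/2$. So the sum of $m_vc_v$ over any one depth is at most $2c_o$, and $\sum_{v\ne o}m_vc_v\le2Hc_o$. The expected number of unserved requests is therefore at most $2H\Gamma$.

The movement cost is at most $\int\sum_v\ell_v|\dot m_v|$. We have $-\dot m_v\le m_v\sum_uc_u/\ell_u$, where $u$ ranges over $v$ and its non-root ancestors. Since $\ell_v\le\ell_u$ for these $u$,
$$\sum_v\ell_v\max(0,-\dot m_v)\le H\sum_{u\ne o}m_uc_u\le2H^2c_o.$$
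The total weighted increase exceeds the total weighted decrease by at most $H\ell_{\max}$. So the movement cost is at most $4H^2\Gamma+H\ell_{\max}$. ∎

### The potential

A *plan* at a node $u$ is a list $y$ of labels such that $uy$ is a node containing all $d$ labels of every server that occurs in $y$. If $y$ has $d_i$ labels of server $i$, put
$$K(y)=\kappa^{\prod_i(1+d_i)-1},\qquad\text{where }\kappa=1+\frac{e}{\delta\varepsilon}.$$

Suppose $y$ is non-empty and its first label belongs to server $i$ and has length $\ell$. Let $v$ be the child of $u$ obtained by appending this label. Deleting this label from $y$ gives a plan $y'$ at $v$. Deleting all labels of server $i$ from $y$ gives a plan $y''$ at $u$. Observe that $K(y)=\kappa K(y')K(y'')$.

**Definition 11.** The *potential* is $\Psi(u,y)=0$ if $y$ is empty. Otherwise it is defined by
$$e^{\Psi(u,y)/\ell}=e^{\Psi(u,y'')/\ell}+\frac{K(y'')}{\delta}\,\pi_v\,e^{(\Psi(v,y')+\ell-P_v)/\ell}.$$

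**Lemma 12.** *Let $\ell>0$ be at least every length in $y$, and let $W=e^{\Psi(u,y)/\ell}$. Let $\chi=0$ if $uy$ covers the current request, and $\chi=1$ otherwise. Then $1\le W\le K(y)$ and*
$$\ell\dot W\ge\lambda_uW-\chi\min\{W,\ K(y)g_u(\ell)\}.$$

*Proof.* We use induction on the number of labels in $y$. If $y$ is empty, then $W=1$. The claim holds because $\lambda_u=0$ when $\chi=0$, and $\lambda_u\le\min\{1,g_u(\ell)\}$ always.

Let $y$ be non-empty. The differential inequality says that $\dot\Psi\ge\lambda_u-\chi\min\{1,K(y)g_u(\ell)/W\}$. Since $\Psi\ge0$, all claims get weaker as $\ell$ grows. So we may take $\ell$ to be the length of the first label.

Write $K',W'$ and $K'',W'',\chi''$ for the quantities belonging to $(v,y')$ and $(u,y'')$, with this same $\ell$. As $vy'=uy$, the first pair has the same $\chi$. Put $g=g_u(\ell)$ and $B=e^{1-P_v/\ell}\in[1,e]$. Then
$$W=W''+X,\qquad\text{where }X=(K''/\delta)\,\pi_vW'B.$$
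Hence $1\le W\le K''+eK'K''/\delta\le K(y)$.

Differentiate $X$, and use (1) and the induction hypothesis for $W'$:
$$\ell\dot X\ge(\lambda_u-c_v+\lambda_v-\dot P_v)X+\mathbb I[v\text{ req.}]\,K''gW'B-\chi\,\frac{K''}{\delta}\pi_vB\min\{W',K'g_v(\ell)\}.$$
By (2), the first bracket is at least $\lambda_u$, and $\pi_vg_v(\ell)\le\pi_vc_v/\varepsilon\le g/\varepsilon$. Adding the induction hypothesis for $W''$ gives
$$\ell\dot W\ge\lambda_uW+\mathbb I[v\text{ req.}]\,K''g-\chi''\min\{W'',K''g\}-\chi\min\Big\{X,\frac{eK'K''g}{\delta\varepsilon}\Big\}.$$

If $\chi=1$, the two subtracted terms total at most $\min\{W,K(y)g\}$. If $\chi=\chi''=0$, nothing is subtracted. If $\chi=0$ and $\chi''=1$, then $uy$ covers the request through server $i$. In that case $v$ is requested, and the term $K''g$ pays for the loss. ∎

Put $K_*=\kappa^{(d+1)^k}$.

**Lemma 13.** *For every sequence $\sigma$ and every set $Z$ of its requests,*
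$$\Gamma\le(\mathrm{OPT}(\sigma\setminus Z)+2\ell_{\max})\ln K_*+\frac{K_*}{\varepsilon}\sum_{t\in Z}\gamma_t.$$

*Proof.* Take an optimal route for $\sigma\setminus Z$. Fill its blanks, and extend it to $Z$, without adding any movement. List the $kd$ labels of its current configuration by decreasing length, breaking ties by label index and then by server. This is a plan $y$ at $o$.

Put $\Phi=\Psi(o,y)-P_o$. It ranges over an interval of length at most $2\ell_{\max}\ln K_*$. By Lemma 12 and (2),
$$\dot\Phi\ge c_o-\chi\min\{1,K_*c_o/\varepsilon\}.$$
So during request $t$, the value $\Phi$ gains at least $\gamma_t-\chi$ if $t\notin Z$, and at least $\gamma_t-K_*\gamma_t/\varepsilon$ if $t\in Z$.

It remains to show that moving one server by a distance $\rho$ changes $\Psi(o,y)$ by at most $\rho\ln K_*$. By Observation 9, the old and new plans have the same prefix of labels longer than $\rho$. They also have the same number of labels of each server. We prove the bound for any two such plans at a common node, by induction on the length of this prefix.

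If the prefix is empty, both potentials lie in $[0,\rho\ln K_*]$ by Lemma 12. Otherwise, Definition 11 uses the same $v$, $\ell$ and $K(y'')$ for both plans. The function it applies to the pair $(\Psi(u,y''),\Psi(v,y'))$ is $1$-Lipschitz in the maximum norm, which completes the induction. ∎

*Proof of Theorem 2 and its generalized version.* Take $Z=\emptyset$ and combine Lemmas 7, 10 and 13. The ratio is $6H^2(d+1)^k\ln\kappa$, and $\kappa=O(k^3d^2)$. ∎

The following consequence is all that we need from this section later. Let $K$ be the value of $48H^2K_*$ for $d=1$, so that $\ln K=O(2^k\log2k)$.

**Corollary 14.** *Let every $M_i$ have aspect ratio at most $\Delta$, and let $\mathrm{OPT}(\sigma)>0$. There is a probability measure $\mu$ on the requests of $\sigma$ such that $\mu(Z)\le1/K$ implies $\mathrm{OPT}(\sigma\setminus Z)\ge\mathrm{OPT}(\sigma)/(K\Delta)$.*

*Proof.* Raise every nonzero distance in $M_i$ to the diameter of $M_i$. This multiplies each optimum by a factor in $[1,\Delta]$. So it suffices to treat uniform spaces, with $\Delta=1$. We view these as the leaves of stars.

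Run the algorithm on $n$ consecutive copies of $\sigma$. Let the measure of a request be the sum of $\gamma_t/\Gamma$ over its copies. (For large $n$ we have $\Gamma>0$, by Lemma 10.) The optimum of $n$ copies of $\sigma$ is at least $n\,\mathrm{OPT}(\sigma)$. The optimum of $n$ copies of $\sigma\setminus Z$ is at most $2n\,\mathrm{OPT}(\sigma\setminus Z)$, because a route can walk back to its start after each copy.

If $\mu(Z)\le1/K$, the last term in Lemma 13 is at most $\Gamma/2$. With Lemma 10, we get
$$n\,\mathrm{OPT}(\sigma)\le24H^2\ln K_*\cdot n\,\mathrm{OPT}(\sigma\setminus Z)+c',$$
where $c'$ depends on neither $n$ nor $Z$. Choose $n\ge2c'/\mathrm{OPT}(\sigma)$. ∎

## 4 Cells and Selected Requests

From now on, the $M_i$ are arbitrary spaces of aspect ratio at most $\Delta$. The next lemma limits how often we can find a region that is expensive now but was cheap so far.

**Lemma 15.** *Let $s,T\ge0$ and $b>0$. Let $\sigma_1,\dots,\sigma_n$ be request sequences and $x_1,\dots,x_n$ be tuples such that, for every $t$,*
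$$\mathrm{OPT}(\sigma_t|_{x_t,5s})\ge b\qquad\text{and}\qquad\sum_{t'<t}\mathrm{OPT}(\sigma_{t'}|_{x_t,s})\le T.$$
*Then $n\le(1+K\Delta T/b)(k^2K+1)^k$.*

*Proof.* Let $\mu_t$ be the measure that Corollary 14 gives for $\sigma_t|_{x_t,5s}$, viewed as a measure on $\sigma_t$. Call $p\in M_i$ *heavy for $t$* if $\mathrm{dist}(p,x_t[i])>4s$ and the requests $r$ of $\sigma_t$ with $\mathrm{dist}(r[i],p)\le s$ have measure more than $1/(kK)$.

Choose a maximal set of heavy points of $M_i$ with pairwise distances more than $2s$. Their balls of radius $s$ are disjoint, so there are at most $kK$ of them. Every heavy point of $M_i$ is within $2s$ of one of these *representatives*.

Suppose no entry of a tuple $x$ is heavy for $t$. Let $Z$ consist of the requests $r$ of $\sigma_t$ for which some $i$ satisfies $\mathrm{dist}(r[i],x[i])\le s$ and $\mathrm{dist}(x[i],x_t[i])>4s$. Then $\mu_t(Z)\le1/K$. Outside $Z$, every entry that survives in $\sigma_t|_{x,s}$ also survives in $\sigma_t|_{x_t,5s}$. Hence $\mathrm{OPT}(\sigma_t|_{x,s})\ge b/(K\Delta)$.

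It follows that $x_t$ has an entry heavy for $t'$ for all but at most $K\Delta T/b$ indices $t'<t$. Greedy coloring now splits the indices into at most $1+K\Delta T/b$ *chains*. Here a chain is a set in which $x_t$ has an entry heavy for $t'$ whenever $t'<t$.

Call coordinate $i$ *tied* in a chain if the entries $x_t[i]$ of its members are non-blank and pairwise within $4s$. A tied coordinate never supplies the heavy entry. We show by induction that a chain with at most $f$ untied coordinates has at most $(k^2K+1)^f$ members. This is clear for $f=0$.

For $f>0$, let $t'$ be the first member. Group the other members according to a coordinate in which they are heavy for $t'$, and a representative within $2s$ of that entry. There are at most $k^2K$ groups. Each is a chain in which one more coordinate is tied. So the chain has at most $1+k^2K(k^2K+1)^{f-1}\le(k^2K+1)^f$ members. ∎

### Scales

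Put $\tau=\lceil k^2(\log_2\Delta+2)\rceil$. Multiply all distances by a common factor so that every nonzero distance is at least $2\tau^3$. This does not change the original problem.

Let $s_1<\dots<s_L$ be the powers $s$ of $\tau$ for which $(s/\tau,s]$ contains a distance of some $M_i$. Each space contributes at most $\log_2\Delta+2$ of them, so $L\le\tau/k$. Put
$$s_0=0,\qquad a_0=\tau,\qquad a_j=\frac{s_j}{2\tau}\quad(1\le j\le L).$$
We will use three facts.

- All distances are at most $s_L$.
- For $j\ge1$, a distance in $M_i$ that is at most $2a_j$ is at most $s_{j-1}$.
- For $j\ge1$, we have $\tau\le a_{j-1}\le a_j/\tau$.

### Selection

We partition the input online into intervals called *level-$j$ cells*, for each $j\in\{0,\dots,L\}$. Each level refines the next higher one. We also mark some requests as *selected*. For an interval $I$, let $I^*$ denote its subsequence of selected requests.

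**Definition 16.** The tuples *eligible* for a level-$L$ cell are those without blanks. For a level-$j$ cell with $j<L$, let $E$ be the part of the enclosing level-$(j+1)$ cell that precedes it. A tuple $x$ is *eligible* for this cell if
$$\mathrm{OPT}(E^*|_{x,s_j})\le3a_{j+1}.$$

An arriving request joins the current cell of every level. It is *selected* if some tuple eligible for the current level-$0$ cell does not serve it. In that case, call the current level-$j$ cell $J$ *full* if some tuple $x$ eligible for $J$ satisfies
$$\mathrm{OPT}(J^*|_{x,5s_j})\ge a_j/\tau.$$
The full cell of the highest level, and all current cells of lower levels, end with this request.

This process is deterministic, and eligibility for a cell is known when the cell begins. A selected request always makes the level-$0$ cell full. So a level-$0$ cell contains at most one selected request.

Put $F=5\tau K\Delta(k^2K+1)^k$ and $\theta=F^{-L}$.

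**Lemma 17.** *Every level-$j$ cell $J$ satisfies $\theta|J^*|\le a_j/\tau$. If $x$ is eligible for $J$, then $\mathrm{OPT}(J^*|_{x,5s_j})\le2a_j/\tau$. The whole input satisfies $\theta|\sigma^*|\le\mathrm{OPT}(\sigma)+a_L$.*

*Proof.* Consider the level-$j$ cells inside one level-$(j+1)$ cell. All but possibly the last end by becoming full. By Observation 6, their selected requests and the tuples witnessing fullness satisfy Lemma 15 with $s=s_j$, $b=a_j/\tau$ and $T=3a_{j+1}$. So there are at most $Fa_{j+1}/a_j$ such cells, including the last. Multiplying over the levels, a level-$j$ cell has at most $F^ja_j/a_0=F^ja_j/\tau$ selected requests. This is the first claim.

The second claim holds because $J$ is not full before its last request, and that request adds at most $1\le a_j/\tau$.

For the third claim, note that the masks at level $L$ blank nothing. So every level-$L$ cell except possibly the last has optimum at least $a_L/\tau$. There are thus at most $1+\tau\,\mathrm{OPT}(\sigma)/a_L$ such cells, and the first claim applies to each. ∎

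## 5 Recursive Construction of Strategies

For a level $j$ and a tuple $x$, define the *size* of an interval $I$ as
$$\|I\|_{j,x}=\mathrm{OPT}(I^*|_{x,5s_j})+\theta|I^*|.$$
Size is monotone, is superadditive over disjoint intervals, and grows by at most $2$ per request. Put
$$\Lambda=\ln(1+2k\tau/\theta),\qquad\alpha_0=80k^2\tau^3\Lambda,\qquad\alpha_j=e^{12k/\tau}\alpha_{j-1}.$$

**Definition 18.** A *level-$j$ strategy* is a randomized online algorithm that can be launched at any request with any tuple $x$ as its *center*. It has access to the earlier requests, and it outputs a route from the launch onward. Let $I$ be any interval that begins at the launch and meets only level-$j$ cells for which $x$ is eligible. The strategy must satisfy the following on $I$.

1. The $i$'th entry of every tuple it outputs is blank or within $10s_j$ of $x[i]$.
2. Its expected cost on all requests of $I$, selected or not, is at most $\alpha_j(\|I\|_{j,x}+a_j)$.

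Always outputting $x$ is a level-$0$ strategy. Indeed, an eligible $x$ serves all unselected requests, so its cost is exactly $\mathrm{OPT}(I^*|_{x,0})$.

Now fix $j\ge1$ and a center $x$, and assume that a level-$(j-1)$ strategy exists. Write $\|I\|=\|I\|_{j,x}$ and
$$a=a_j,\qquad D=20ks_j=40k\tau a,\qquad h=\lceil a/(k\tau)\rceil,\qquad N=\lfloor2a/\theta\rfloor+h.$$

We first describe a *phase routine*. It is always started at the first request of a level-$j$ cell. Let $r_1,r_2,\dots$ be the selected requests from that moment on, masked with center $x$ and radius $5s_j$. There is one expert for each $(t_1,\dots,t_k)\in\{1,\dots,N\}^k$, and it behaves as follows.

1. It maintains a center $x'$. The entry $x'[i]$ is blank until $r_{t_i}$ arrives, and equals $r_{t_i}[i]$ from then on.
2. It follows a level-$(j-1)$ strategy with center $x'$, and launches a new one whenever $x'$ changes.
3. It quits as soon as $x'$ is not eligible for the current level-$(j-1)$ cell.

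Every position used by an expert for server $i$ is within $5s_j+10s_{j-1}\le10s_j$ of $x[i]$. So each junction between pieces of routes costs at most $D$. The phase routine combines the experts by Lemma 8, with $\varepsilon=1/\tau$.

**Lemma 19.** *Let $I$ begin at the start of the phase routine and satisfy $\|I\|\le2a$. Then the expected cost of the routine on $I$, plus $D$, is at most*
$$(1+1/\tau)\,\alpha_{j-1}\big(\|I\|+(k+3)a/\tau\big).$$

*Proof.* Let $n=|I^*|\le2a/\theta$, and fix an optimal route $R$ for $r_1,\dots,r_n$. Its cost is at most $2a$. Hence all its positions for any one server are within $s_{j-1}$ of each other.

Let $U_i$ be the set of indices $t$ at which $R$ serves $r_t$ with server $i$. Call an expert *good* if, for every $i$, its $t_i$ is among the $h$ smallest elements of $U_i\cup\{n+1,\dots,n+h\}$. The good experts form a fraction $(h/N)^k\ge e^{-k\Lambda}$ of all experts.

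Consider a good expert. If $r_{t_i}$ has arrived, then $x'[i]$ is a position of server $i$ in $R$. The ball of radius $s_{j-1}$ around it then contains all such positions. Also, fewer than $h$ elements of $U_i$ precede $t_i$. So masking each request with radius $s_{j-1}$ and the center $x'$ held at its arrival adds at most $k(h-1)\le a/\tau$ to the cost of $R$. Masking with a later value of $x'$ blanks no more than this.

The set $E$ in Definition 16, for the current level-$(j-1)$ cell, lies inside $I$. This is because $I$ begins with a level-$j$ cell. Therefore $\mathrm{OPT}(E^*|_{x',s_{j-1}})\le2a+a/\tau\le3a$, and the expert does not quit.

The expert launches at most $k+1$ strategies. By the same comparison with $R$, the sizes of their intervals, each taken at level $j-1$ with its own center, sum to at most $\|I\|+a/\tau$. Since $a_{j-1}\le a/\tau$, the expert's expected cost is at most
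$$C=\alpha_{j-1}\big(\|I\|+(k+2)a/\tau\big)+kD.$$

By Lemma 8, the routine's expected cost is at most $(1+1/\tau)(C+\tau kD\Lambda)$. The claim follows from
$$(k+1)D+\tau kD\Lambda\le2\tau kD\Lambda=\alpha_0a/\tau.\qquad∎$$

**Lemma 20.** *A level-$j$ strategy exists for every $j\le L$.*

*Proof.* We use induction on $j$, with the notation above. The strategy repeats rounds that consist of two steps.

1. *Finish the cell.* Simulate the phase routine from the first request of the current level-$j$ cell, even if that request is in the past. Follow it until the cell ends.
2. *Run a phase.* Start the phase routine afresh at the next request. Follow it until the interval it has served has size at least $a$.

The first property in Definition 18 is inherited from the experts. For the second, let $I$ be an interval as in that definition.

In step 1, the center $x$ is eligible for the cell. By Lemma 17, the simulated interval has size at most $3a/\tau\le2a$. In step 2, the interval has size at most $a+2\le2a$. So Lemma 19 applies to both steps, and it also pays for the junction before each step.

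The intervals of step 2 are disjoint parts of $I$. Their sizes therefore sum to at most $\|I\|$, and there are at most $\|I\|/a+1$ rounds. The expected cost is at most
$$(1+1/\tau)\,\alpha_{j-1}\Big(\|I\|+\Big(\frac{\|I\|}{a}+1\Big)\frac{(2k+9)a}{\tau}\Big)\le(1+1/\tau)(1+11k/\tau)\,\alpha_{j-1}(\|I\|+a).$$
This is at most $\alpha_j(\|I\|+a)$. ∎

## 6 Online Algorithm and its Analysis

*Proof of Theorems 1 and 4.* The part of Theorem 4 about trees was proved in Section 3. For the rest, launch the level-$L$ strategy at the first request, with any center $x$ that has no blanks. This center is eligible for every level-$L$ cell, and its mask blanks nothing. By Lemmas 17 and 20, the expected cost on $\sigma$ is at most
$$\alpha_L\big(\mathrm{OPT}(\sigma^*)+\theta|\sigma^*|+a_L\big)\le2\alpha_L\big(\mathrm{OPT}(\sigma)+a_L\big).$$
By Lemma 7, we obtain a $2\alpha_L$-competitive algorithm.

Since $L\le\tau/k$, we have $\alpha_L\le e^{12}\alpha_0=O(k^2\tau^3\Lambda)$. Moreover,
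$$\tau=O(k^2\log2\Delta),\qquad\Lambda=O(L\ln F)=O\big(k\log(2\Delta)\cdot(k2^k\log2k+\log2\Delta)\big).$$
Hence $\alpha_L=O(2^kk^{11}\log^5(2\Delta))$. ∎

## 7 Concluding Remarks and Open Problems

The tower behavior of randomized weighted and generalized $k$-server arises only on metrics whose aspect ratio is itself a tower of nearly the same height. Below that range, the ratio is polynomial in $2^k$ and $\log\Delta$. We have not optimized the exponent of $\log\Delta$, and its true value lies between $1/3$ and $5$. It would be interesting to know whether the two factors in Theorem 1 must be multiplied, or whether $2^k\mathrm{poly}(k)+\mathrm{poly}(k,\log\Delta)$ is achievable.

Our algorithms are not efficient, since they simulate very large families of experts. The trade-off between memory and competitive ratio raised in [BMC25] remains open.

## Appendix A: Missing Proofs from Section 2

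*Proof of Lemma 7.* Give each request to the route algorithm $\lceil2\,\mathrm{diam}(M_1)\rceil$ times in a row. The optimal route for the repeated sequence costs no more than the original optimum.

Move the servers along the route, leaving a server in place while its entry is blank. The first placements cost at most $\sum_i\mathrm{diam}(M_i)$. If the route serves some copy of a request, the request is served. Otherwise, its penalties pay for a round trip of server $1$ to the request. ∎

*Proof of Lemma 8.* Let $C_f(t)$ be the expected cost of expert $f$ on the first $t$ requests. It is known once request $t$ is seen. Put $\eta=\varepsilon/D$, and let $S_t$ be the average of $e^{-\eta C_f(t)}$ over the experts, so that $S_0=1$.

At time $t$, follow expert $f$ with probability $p_t(f)\propto e^{-\eta C_f(t)}$. Couple consecutive choices optimally and independently of the experts' randomness.

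Since $p_{t-1}(f)\ge p_t(f)S_t/S_{t-1}$, the probability of switching is at most $1-S_t/S_{t-1}\le\ln(S_{t-1}/S_t)$. By Jensen's inequality, the expected cost of the followed expert in step $t$ is at most
$$\frac1\eta\ln\sum_{f:\,p_t(f)>0}p_t(f)\,e^{\eta(C_f(t)-C_f(t-1))}\le\frac1\eta\ln\frac{S_{t-1}}{S_t}.$$
The total up to time $t$ is thus at most $(1/\eta+D)\ln(1/S_t)$. The lemma follows because $S_t\ge qe^{-\eta C}$. ∎

## Appendix B: Lower Bounds for Weighted $k$-Server

Here we work with the original weighted problem, without penalties. Fix $d$ and an integer $\beta\ge2$. The points are the leaves of a complete tree of depth $d$ and sufficiently large degree. Two leaves whose lowest common ancestor has height $g$ are at distance $\beta^{g-1}$. This is a tree metric of depth $d$ with aspect ratio $\beta^{d-1}$.

**Definition 21.** For $j<k$, a *$(j,N,\eta)$-gadget* consists of weights $w_1,\dots,w_j$, a set $X$ of points, and a number $E>0$. For every list $Q$ of $N$ distinct points outside $X$, it also specifies a sequence $\sigma(Q)$ of requests in $X\cup Q$. From any initial positions, the following must hold.

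1. For each $q\in Q$, servers $1,\dots,j$ can serve all requests of $\sigma(Q)$ other than those to $q$ at cost at most $\eta E$.
2. If servers $j+1,\dots,k$ stand still outside $Q$, then servers $1,\dots,j$ pay at least $E$ to serve $\sigma(Q)$.

A $(3,4,\eta)$-gadget exists for every $\eta>0$. Take three servers of weight $1$, and cycle through the four points of $Q$ sufficiently many times, $E$ being the number of cycles.

**Lemma 22.** *Let $j+1<k$, $m\ge1$, $1\le h\le d$, $hm<N$, and $N'\le(N-hm)(m+1)^h$. A $(j,N,\eta)$-gadget yields a $(j+1,N',\eta')$-gadget with $\eta'=k((m+1)^h\eta+5d/\beta)$.*

*Proof.* Put $w_{j+1}=E$. Choose $k$ complete $(m+1)$-ary subtrees of height $h$, whose leaf sets are disjoint from each other and from $X$. Call them *copies*.

Given a list $Q'$ of $N'$ points, assign to each leaf of each copy $N-hm$ further points, its *tags*. Within a copy, all tags are distinct. Exactly $N'$ of them are the points of $Q'$, and the others are fixed new points private to the copy. The new set $X'$ consists of $X$, the leaves of the copies, and the private tags.

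For each vertex $v$ of a copy, fix a leaf $p(v)$ of the copy below it. The *inherited points* of $v$ are the points $p(u)$, where $u$ is a sibling in the copy of $v$ or of one of its non-root ancestors. The root of a copy has none. For a leaf $z$, let $Q_z$ consist of its tags and its $hm$ inherited points, so that $|Q_z|=N$.

Define the *run* of a vertex as follows.

- The run of a leaf $z$ is $\sigma(Q_z)$.
- The run of a vertex of height $1$ performs the run of each child once.
- The run of a higher vertex performs, for each child in turn, the run of that child $\beta$ times.

The new sequence goes through the copies in turn and performs the run of each root $\beta^{d-h+1}$ times. Put $E'=\beta^dE$.

*Property 2.* Some copy has none of the servers $j+2,\dots,k$ on its leaves or tags. We claim that, in this copy, the run of a vertex $v$ of height $g\ge1$ costs at least $\beta^{g-1}E$, provided server $j+1$ avoids the inherited points of $v$. Applied to the root, this gives the required cost $E'$.

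The claim is clear if server $j+1$ makes a move of length at least $\beta^{g-1}$. Otherwise it stays in one subtree of height $g-1$.

If $g=1$, it stands still at a point $y$, and some child $z$ has $y\notin Q_z$. Indeed, take $z=y$ if $y$ is a child, and otherwise take a child of which $y$ is not a tag. The run of $z$ costs at least $E$.

If $g>1$, take the child whose subtree contains the server, or any child if there is none. The server avoids the inherited points of that child. By induction, each of that child's $\beta$ runs costs at least $\beta^{g-2}E$.

*Property 1.* Fix $q\in Q'$. In each copy, $q$ is a tag of some leaf $z$, and server $j+1$ first moves to $z$. Consider the run of an ancestor $v$ of $z$, and let $u$ be its child containing $z$. The server waits at $p(u)$ during the runs of the other children. It returns to $z$ for the runs of $u$, and again at the end.

Let $C_g$ bound the distance it travels in the run of the ancestor of height $g$. We may take $C_1=0$ and $C_g=\beta C_{g-1}+4\beta^{g-2}$, so $C_h\le4h\beta^{h-2}$. Including the first move, the server pays at most $(1+4h)\beta^{d-1}E\le5dE'/\beta$ per copy.

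During the run of any leaf $z'\ne z$, it stands on a point of $Q_{z'}$. During the run of $z$, the excluded point $q$ belongs to $Q_z$. So servers $1,\dots,j$ pay at most $\eta E$ per leaf run. There are $(m+1)^h\beta^d$ leaf runs per copy. Summing over the $k$ copies gives the cost $\eta'E'$. ∎

**Lemma 23.** *A $(k-1,N,\eta)$-gadget with $\eta\le(N+1)^{-2}$ implies a lower bound of $(\ln N)/2$ on the randomized competitive ratio.*

*Proof.* Put $w_k=E$, and choose a set $P$ of $N+1$ sibling leaves outside $X$. In each round, draw $z\in P$ uniformly at random and issue $\sigma(P\setminus\{z\})$. With probability at least $1/(N+1)$, the algorithm's server $k$ starts the round outside $P\setminus\{z\}$. The round then costs at least $E$, whether or not that server moves.

The offline solution moves server $k$ only when its point is drawn. It moves it to the point of $P$ whose next draw is farthest in the future. By the coupon collector bound, the expected time between such moves is at least $(N+1)\ln N$ rounds. Its other servers pay at most $\eta E$ per round. In the long run, it pays at most $2E/((N+1)\ln N)$ per round in expectation. ∎

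*Proof of Theorem 3.* We may assume that $k$ is large enough for the steps below, since otherwise the claims are trivial or excluded by the choice of $C$. Start with the $(3,4,\eta)$-gadget, and apply Lemma 22 until $j=k-1$.

(a) Use the following parameters.

- While $N\le d$, take $m=1$ and $h=N-1$. This replaces $N$ by $2^{N-1}$.
- Then take one step with $m=1$ and $h=d$. This gives $N\ge\max\{4,2^d\}$.
- Then take five steps with $m=h=1$. Each replaces $N$ by $2(N-1)\ge3N/2$.

After these $\log^*d+O(1)$ steps, we have $N\ge2(d+1)^2$. In all later steps, take $h=d$ and $m=\lfloor N/(d+1)\rfloor$. This allows $N'\ge(N/(d+1))^{d+1}$, so each step multiplies $\log_2(N/(d+1)^2)$ by at least $d+1$.

The values of $N$ do not depend on $\beta$ or on the initial $\eta$. We can therefore choose these two so that Lemma 23 applies at the end. It gives the ratio $\Omega((d+1)^{k-\log^*d-O(1)})$.

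(b) Uniform metrics force the ratio $\Omega(2^k)$ [AC21]. So we may assume that $\log_2\Delta\ge2^k$ and that $\Delta$ exceeds a large constant. Put $d=\lfloor(\log_2\Delta)^{1/3}\rfloor$, so that $k=O(\log d)$.

In every step, take $m=1$, $h=\min\{d,N-1\}$ and $N'=2^h$. Then $N$ reaches $2^d$ within $\log^*d+O(1)$ steps and stays there. With $A=k2^d$, each step gives $\eta'\le A(\eta+5/\beta)$. Starting from $\eta=1/\beta$, we end with $\eta\le6kA^k/\beta$.

So $\beta=24k4^dA^k$ suffices for Lemma 23, which gives the ratio $\Omega(d)$. The logarithm of the aspect ratio is at most $d\log_2\beta=O(d^2\log d)$, which is less than $\log_2\Delta$. ∎
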